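\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand\bR{\mathbb{R}}
\newcommand\bH{\mathbb{H}}
\newcommand\cL{\mathcal{L}}
\newcommand\cA{\mathcal{A}}
\newcommand\cR{\mathcal{R}}
\newcommand\fg{\mathfrak{g}}
\newcommand\loc{\mathrm{loc}}
\newcommand\ad{\operatorname{ad}}

\begin{document}

\title[A necessary and sufficient H\"ormander condition]
{A necessary and sufficient H\"ormander condition for subellipticity
of parabolic equations with coefficients measurable in time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study parabolic sums of squares with drift whose vector fields are
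smooth in space and merely measurable in time. We introduce a bracket
condition in which the diffusion fields are transported by the drift,
commuted at different times, and averaged. It holds with exponent
$\kappa$ if and only if solutions locally gain $2/\kappa$ space
derivatives in the $\cL_p$ Sobolev scale, for one, or equivalently for
every, $p\in(1,\infty)$. This extends a theorem of Krylov to operators
for which the drift is needed, and gives the optimal gain. The key
step of the proof is probabilistic. We also show that the pointwise
H\"ormander condition including the drift does not imply
hypoellipticity in this setting.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the operator
\begin{equation}\label{eq:L}
L=\partial_t-\sum_{k=1}^{d_1}L_k^2+L_0 ,
\end{equation}
where $L_0,\dots,L_{d_1}$ are vector fields in $\bR^d$ that are smooth
in $x$ and merely measurable in $t$. We determine exactly when the
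solutions of $Lu=f$ have $\varepsilon>0$ more space derivatives than $f$.

For smooth coefficients, hypoellipticity under the bracket condition
is due to H\"ormander \cite{Ho}, and the sharp gain in $\cL_p$ is due
to Rothschild and Stein \cite{RS}. Fefferman and Phong \cite{FP}
characterized subellipticity of self-adjoint operators. Cattiaux and
Mesnager \cite{CaM} treated coefficients that are H\"older continuous
in $t$ by the Malliavin calculus.

The closest earlier work is that of Krylov \cite{Kr1}, who allowed
measurable dependence on $t$. He proved hypoellipticity in $x$
assuming that, at each fixed time, the brackets of
$L_1,\dots,L_{d_1}$ of length at most $r$ span $\bR^d$ uniformly. His
argument gains $2^{1-r}$ derivatives in $\cL_2$. He points out that it
does not handle $L_0$, and he asks for a probabilistic proof. The same
restricted condition is used for stochastic equations in
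\cite{Kr2,Qi}. Bramanti \cite{Br} gave a different approach on Carnot
groups. Measurable dependence on $t$ has also been studied for
equations with the chain structure of Kolmogorov type \cite{CHM,LPP},
where much less smoothness in $x$ is needed, and for degenerate
coefficients independent of $x$ \cite{KK}.

We replace the restricted condition with one that takes the drift into
account and involves no time derivatives. It is necessary and
sufficient for any prescribed gain $\varepsilon\in(0,2]$, in any of the
spaces $\cL_p$, $1<p<\infty$. Under Krylov's assumption the gain is
$2/r$. For smooth coefficients we recover the parabolic H\"ormander
condition and the exponent of Rothschild and Stein. Operators may be
hypoelliptic without gaining any derivatives, even when their
coefficients are smooth (see \cite{KS}), and we do not characterize those.

The key estimate is obtained from It\^o's formula, and it uses neither
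the Malliavin matrix nor Norris's lemma. Several of our tools are
borrowed. Passing to a free nilpotent group comes from \cite{RS} and,
for diffusions, from stochastic Taylor expansions \cite{BA}. Estimating
differences along commutators of flows goes back to \cite{Ho}. The
passage from $\cL_2$ to $\cL_p$ follows the scheme of \cite{DR}. The
coordinates used for the converse are a variant of those in
\cite{NSW,St}.

Section \ref{s:main} contains the main result. Sections \ref{s:facts}
and \ref{s:prelim} are preparatory, and the main estimates are proved
in Section \ref{s:global}. Sufficiency of the condition is established
in Section \ref{s:suff} and necessity in Section \ref{s:nec}. Examples
are given in Section \ref{s:ex}.

We use the following notation. We write $D_i=\partial/\partial x^i$,
$D$ for the gradient, and $B_R(x)$ for a ball. A vector field is
identified with the corresponding first-order operator, and $\exp V$
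is its flow at time one. The pull-back of $V$ by a diffeomorphism $F$
is $F^*V=(DF)^{-1}V\circ F$. Set
$H^m_p=(1-\Delta)^{-m/2}\cL_p(\bR^d)$ and $H^m=H^m_2$. The norm of
$\cL_p(\bR^d)$ is $\|\cdot\|_p$. The letter $N$ stands for various
positive constants.

\section{The bracket condition, main ideas, and the main result}
\label{s:main}

Let $Q=(0,1)\times\bR^d$. As in \cite{Kr1}, $BC^\infty_b$ denotes the
class of measurable functions on $Q$ that are smooth in $x$, with every
$x$-derivative of order $\ge0$ bounded on $Q$. In \eqref{eq:L} we take
$L_k=\sum_i\sigma^{ik}(t,x)D_i$ with real $\sigma^{ik}\in BC_b^\infty$.
Fix an open set $G\subset Q$.

Put $\bH^m_p=\cL_p((0,1),H^m_p)$. We write $u\in\bH^m_{p,\loc}(G)$ if
$\zeta u\in\bH^m_p$ for all $\zeta\in C_0^\infty(G)$. A distribution
$u$ on $G$ is called \emph{admissible} if for each
$\zeta\in C_0^\infty(G)$ there is an $n\in\bR$ such that
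$\zeta u\in\cL_1((0,1),H^n)$. For such $u$ the distribution $Lu$ is well
defined. Elements of $\bH^m_{p,\loc}(G)$ are admissible. If both $u$
and $Lu$ are admissible, then each $\zeta u$ is an absolutely continuous
function of $t$ with values in some $H^n$, and hence belongs to some
$\bH^{n'}_p$.

Let $\Psi_{s,t}$ be the flow of the drift:
$\partial_t\Psi_{s,t}(x)=\sigma^0(t,\Psi_{s,t}(x))$ and
$\Psi_{s,s}(x)=x$. Set
$$
L^s_k(t)=\Psi_{s,t}^*L_k(t),\qquad k=1,\dots,d_1 .
$$
For an integer $r\geq1$, $I=(s,s+\tau)\subset(0,1)$, and
$x,\xi\in\bR^d$, define
\begin{multline*}
\Gamma_r(s,x,\tau,\xi)=\sum_{n=1}^r\ \sum_{k_1,\dots,k_n=1}^{d_1}\\
\int_{I^n}\Big(\xi\cdot\big[L^s_{k_1}(t_1),\big[L^s_{k_2}(t_2),\dots,
L^s_{k_n}(t_n)\big]\cdots\big](x)\Big)^2dt_1\cdots dt_n .
\end{multline*}
The brackets are taken in $x$, and each field has its own time
variable. For $n=1$ the bracket is the field itself.

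\begin{definition}
Let $\kappa\ge1$ be real and let $r$ be its integer part. Condition
$(\mathrm H_\kappa)$ holds in $G$ if for every compact $K\subset G$
there are $\nu,\tau_0>0$ such that
\begin{equation}\label{eq:H}
\Gamma_r(s,x,\tau,\xi)\ge\nu\tau^\kappa|\xi|^2
\end{equation}
for all $(s,x)\in K$, $0<\tau\le\tau_0$, and $\xi\in\bR^d$.
\end{definition}

Longer brackets would contribute only $O(\tau^{r+1})|\xi|^2$, so
including them would not change the condition.

The role of \eqref{eq:H} can be described informally as follows.
Suppose that $L_0=0$ and $Lu=0$. Then $u(s+\tau)$ is the mean of $u(s)$
composed with a random diffeomorphism, and the variance of this
composition is essentially the energy dissipated during $I$. If little
energy is dissipated, $u(s)$ is almost invariant under the quotient of
two typical diffeomorphisms. A bounded number of such quotients
generates all displacements measured by $\Gamma_r$, whatever the
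dependence on $t$ may be. Under \eqref{eq:H} these include all
displacements of size $\tau^{\kappa/2}$. So frequencies higher than
$\tau^{-\kappa/2}$ cannot survive for a time $\tau$, and this amounts to
a gain of $2/\kappa$ derivatives.

\begin{theorem}\label{t:main}
Let $\kappa\ge1$, $\varepsilon=2/\kappa$, and $c\in BC^\infty_b$. The
following are equivalent.

\emph{(i)} Condition $(\mathrm H_\kappa)$ holds in $G$.

\emph{(ii)} For all $m\in\bR$ and $p\in(1,\infty)$, every admissible $u$
with $(L+c)u\in\bH^m_{p,\loc}(G)$ belongs to
$\bH^{m+\varepsilon}_{p,\loc}(G)$.

\emph{(iii)} For some $m\in\bR$ and $p\in(1,\infty)$, every
$u\in\bH^m_{p,\loc}(G)$ with $(L+c)u\in\bH^m_{p,\loc}(G)$ belongs to
$\bH^{m+\varepsilon}_{p,\loc}(G)$.
\end{theorem}

It is clear that (ii) implies (iii). By the closed graph theorem, (ii)
comes with the interior estimate
$$
\|\zeta u\|_{\bH^{m+\varepsilon}_p}\le
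N\big(\|\zeta_1(L+c)u\|_{\bH^m_p}+\|\zeta_1u\|_{\bH^n_p}\big)
$$
for any $n\in\bR$ and any $\zeta,\zeta_1\in C_0^\infty(G)$ with
$\zeta_1=1$ near the support of $\zeta$.

\begin{corollary}\label{c:hypo}
Suppose that each point of $G$ has a neighborhood in which
$(\mathrm H_\kappa)$ holds for some $\kappa$. Let $p\in(1,\infty)$, let
$u$ be admissible, and let $(L+c)u\in\bigcap_m\bH^m_{p,\loc}(G)$. Then
$u,\partial_tu\in\bigcap_m\bH^m_{p,\loc}(G)$. In particular, $u$ is
smooth in $x$, and all its $x$-derivatives are locally H\"older
continuous in $t$ with exponent $1-1/p$.
\end{corollary}

This follows from (ii), the equation, and Sobolev embeddings. The next
result shows that the case $p=2$ contains the main theorem of \cite{Kr1}.

\begin{corollary}\label{c:restricted}
Let $M$ run through the brackets of $L_1(t),\dots,L_{d_1}(t)$ of length
at most $r$, all fields being taken at the same time. Suppose that on
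each compact subset of $G$ we have
$\sum_M(\xi\cdot M(t,x))^2\ge\nu|\xi|^2$ with some $\nu>0$. Then
$(\mathrm H_r)$ holds in $G$, and so \emph{(ii)} holds with
$\varepsilon=2/r$.
\end{corollary}

\begin{proof}
Pull-backs commute with brackets. So for small $\tau$ and $t\in I$ the
hypothesis holds at $x$ for the fields $L^s_k(t)$, with a smaller $\nu$.
The $(r-1)$-jets of these fields at $x$ range over a bounded subset of a
finite-dimensional space. Hence, for any $\delta>0$, there is a set
$E\subset I$ with $|E|\ge\tau/N(\delta)$ on which the jets oscillate by
at most $\delta$.

Fix $t_0\in E$ and a unit vector $\xi$. Choose a bracket at time $t_0$
whose product with $\xi$ has absolute value at least $1/N$. Replacing the
times in this bracket by arbitrary points of $E$ changes it by at most
$N\delta$. For small $\delta$ we get $\Gamma_r\ge|E|^r/N$.
\end{proof}

\begin{remark}
Suppose that the coefficients are smooth in $(t,x)$, and put
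$T=\partial_t+L_0$. Then $\partial_t^jL^s_k(t)=\ad_T^jL_k$ at $t=s$. Give
the bracket $M=[\ad_T^{j_1}L_{k_1},[\dots,\ad_T^{j_n}L_{k_n}]\cdots]$
the weight $|M|=n+2(j_1+\dots+j_n)$. By Taylor's formula and the
equivalence of norms on polynomials, $\Gamma_r$ is comparable to
$\sum_{|M|\le r}\tau^{|M|}(\xi\cdot M)^2$ up to an error
$O(\tau^{r+1})|\xi|^2$. Thus $(\mathrm H_\kappa)$ says that the brackets
of weight at most $\kappa$ span $\bR^d$ at each point. This is the
parabolic H\"ormander condition with the weights of \cite{RS}.
\end{remark}

\section{Removing the drift, and some known facts}\label{s:facts}

The maps $\Psi_{0,t}$ and their inverses are Lipschitz in $t$ and have
bounded $x$-derivatives of all positive orders. So the substitution
$u(t,x)\to u(t,\Psi_{0,t}(x))$ preserves admissibility and the local
spaces, with $G$ replaced by its preimage. It turns $L$ into
$\partial_t-\sum_k(L^0_k(t))^2$. When $u$ and $Lu$ are admissible, the
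chain rule needed here is justified by mollifying in $x$.

Since $L^0_k(t)=\Psi_{0,s}^*L^s_k(t)$, the new $\Gamma_r$ at $(s,x)$ is
the old one at $(s,\Psi_{0,s}(x))$, up to a linear change of $\xi$ that
is bounded together with its inverse. Hence all three assertions of
Theorem \ref{t:main} are invariant. \emph{Until the end of Section
\ref{s:nec} we assume that $L_0=0$}, so that $L^s_k=L_k$.

No bracket condition is needed in this section. The following lemma is
standard (see \cite{OR} and, for real $m$, \cite{Qi}).

\begin{lemma}\label{l:cauchy}
Let $m\in\bR$, $0\le s<t\le1$, $\phi\in H^m$, $f_0\in\cL_1((s,t),H^m)$,
and $f_k\in\cL_2((s,t),H^m)$ for $k\geq1$. The problem
$Lu=f_0+\sum_kL_kf_k$, $u(s)=\phi$, has a unique solution in
$C([s,t],H^m)$, and
\begin{multline}\label{eq:energy}
\sup_{[s,t]}\|u\|_{H^m}^2+\sum_k\int_s^t\|L_ku\|^2_{H^m}d\theta\\
\le N\Big(\|\phi\|^2_{H^m}+\Big(\int_s^t\|f_0\|_{H^m}d\theta\Big)^2
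+\sum_k\int_s^t\|f_k\|^2_{H^m}d\theta\Big).
\end{multline}
When all the $f$'s vanish, write $u(t)=P_{s,t}\phi$. The operators
$P_{s,t}$ preserve positivity, and Duhamel's formula holds. Their norms
are at most $1$ in $\cL_\infty$ and at most $e^{N_0(t-s)}$ in $\cL_1$,
for some $N_0\ge0$.
\end{lemma}

We recall the reason. The adjoint of $L_k$ in $H^m$ differs from $-L_k$
by a bounded operator. This gives \eqref{eq:energy} for regular
solutions, also after adding a viscosity term, and uniformly in the
viscosity. Existence follows by approximation, and uniqueness follows
from the estimate with $m-2$ in place of $m$. The last assertions are
the maximum principle for $L$ and for its formal adjoint.

Let $\Pi_j$, $j\ge0$, be the usual inhomogeneous Littlewood--Paley
projections to frequencies of order $2^j$. Set $\Pi_j=0$ for $j<0$ and
$\tilde\Pi_j=\Pi_{j-1}+\Pi_j+\Pi_{j+1}$, so that
$\tilde\Pi_j\Pi_j=\Pi_j$. For $1<p<\infty$, the norm $\|\phi\|_{H^m_p}$ is
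equivalent to the $\cL_p(\ell_2)$-norm of $(2^{jm}\Pi_j\phi)_j$, and the
map $(\phi_j)\to(\Pi_j\phi_j)$ is bounded in $\cL_p(\ell_2)$ (see
\cite{Tr}). We also have
\begin{equation}\label{eq:offdiag}
\|\Pi_jP_{s,t}\Pi_i\|_{p\to p}\le N(M,p)\,2^{-M|i-j|},
\qquad M>0,\quad 1<p<\infty .
\end{equation}
For $p=2$ this is \eqref{eq:energy} with $m=\pm M$. For other $p$ it
follows by interpolation with $\cL_1$ and $\cL_\infty$.

Finally, for $\theta\geq0$ and functions $F$ on $Q$, put
$$
S_\theta F(t)=e^{-N_0\theta}P_{t-\theta,t}F(t-\theta)\,1_{t>\theta}.
$$

\begin{lemma}\label{l:max}
Let $R_j>0$ and $M_j=R_j^{-1}\int_0^{R_j}S_\theta\,d\theta$. For
$1<p<\infty$ the map $(F_j)\to(M_jF_j)$ is bounded in $\cL_p(Q,\ell_2)$,
with norm depending only on $p$.
\end{lemma}

\begin{proof}
Both $S_\theta$ and $S_\theta^*$ are strongly measurable semigroups of
positive operators that are contractions in $\cL_1(Q)$ and
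$\cL_\infty(Q)$. For such a semigroup, the maximal function of its
averages is bounded in $\cL_p$, $1<p\leq\infty$, with a constant depending
only on $p$ \cite[Theorem VIII.7.7]{DS}. Positivity and $M_j1\le1$ give
$(M_jF)^2\le M_j(F^2)$. So for $v\ge0$
$$
\int_Qv\sum_j(M_jF_j)^2\le\int_Q\big(\sup_jM_j^*v\big)\sum_jF_j^2 .
$$
Taking $v$ in the dual of $\cL_{p/2}$ proves the claim for $p\ge2$. The
same argument applies to $M_j^*$, and duality gives the case $p<2$.
\end{proof}

\section{Preliminary constructions}\label{s:prelim}

Fix integers $\ell\ge r\geq1$, a point $x_0$, and an interval
$I=(s,s+\rho^2)\subset(0,1)$. The constants in this section do not
depend on $x_0$ or $I$. Given fields $Z_i$ and $J=(i_1,\dots,i_n)$, we
write $|J|=n$ and $Z_J=[Z_{i_1},[Z_{i_2},\dots,Z_{i_n}]\cdots]$.

We first put all the roughness in $t$ into an orthonormal system.

\begin{lemma}\label{l:frame}
There is a number $q=q(d,\ell)$ with the following property. There exist
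vector fields $Z_1,\dots,Z_q$ independent of $t$, and functions
$a^i=(a^i_1,\dots,a^i_{d_1})$, $i\le q$, orthonormal in
$\cL_2(I,\bR^{d_1})$, such that:

\emph{(a)} $\|Z_i\|_{C^n}\le N(n)\rho$ for all $n$.

\emph{(b)} For almost all $t\in I$, the fields
$A_k(t)=\sum_ia^i_k(t)Z_i$ satisfy
$$
|D^\alpha(L_k(t)-A_k(t))(x)|\le N|x-x_0|^{\ell+1-|\alpha|},
\qquad|\alpha|\le\ell,\quad x\in B_1(x_0).
$$

\emph{(c)} For $x\in B_1(x_0)$ and $\xi\in\bR^d$,
$$
\Big|\Gamma_r^{1/2}(s,x,\rho^2,\xi)-\Big(\sum_{|J|\le r}(\xi\cdot
Z_J(x))^2\Big)^{1/2}\Big|\le N|x-x_0|^{\ell+2-r}|\xi| .
$$
\end{lemma}

\begin{proof}
Let $A_k(t)$ be the Taylor polynomial of $L_k(t)$ at $x_0$ of degree
$\ell$, multiplied by a fixed cut-off function of $x-x_0$ that equals
one on $B_1(x_0)$. Then the estimate in (b) holds, and the $A_k(t)$ lie
in a space of vector fields of dimension $q=q(d,\ell)$.

In a basis of this space, the coordinates of $(A_1,\dots,A_{d_1})$ are
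$q$ elements of $\cL_2(I,\bR^{d_1})$. Choose an orthonormal system
$a^1,\dots,a^q$ whose span contains them, and put
$Z_i=\sum_k\int_Ia^i_kA_k\,dt$. Then $A_k=\sum_ia_k^iZ_i$, and (a) follows
from the Cauchy--Schwarz inequality.

The products $a^{i_1}_{k_1}(t_1)\cdots a^{i_n}_{k_n}(t_n)$ are
orthonormal. Hence the sum in (c) is exactly $\Gamma_r$ computed for the
fields $A_k$. It involves derivatives of order at most $r-1$, so (c)
follows from (b).
\end{proof}

Let $\fg=\fg_1\oplus\dots\oplus\fg_\ell$ be the free nilpotent Lie algebra
of step $\ell$ with generators $e_1,\dots,e_q$. Fix a Euclidean norm on it
for which the $e_i$ are orthonormal. We regard $\fg$ as a group under the
Campbell--Hausdorff product. Then $g^{-1}=-g$, and Lebesgue measure is
bi-invariant. For $e\in\fg$, let $X_e$ and $Y_e$ be the left- and
right-invariant vector fields equal to $e$ at the origin.

Let $Z(\cdot)$ be the linear map from $\fg$ to vector fields on $\bR^d$
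such that $Z(e_J)=Z_J$ for $|J|\le\ell$. Set
$$
\pi(g)\phi=\phi\circ\exp Z(g).
$$
Note that $\pi(g^{-1})=\pi(g)^{-1}$. The next lemma says that $\pi$ is
almost a representation, as in the lifting theorem of \cite{RS}.

\begin{lemma}\label{l:rep}
For $e\in\fg$ and smooth $\phi$,
\begin{equation}\label{eq:XY}
X_e\,\pi(g)\phi=\pi(g)\big(Z(e)+E_e(g)\big)\phi,\qquad
Y_e\,\pi(g)\phi=\big(Z(e)+E'_e(g)\big)\pi(g)\phi .
\end{equation}
Here $E_e(g)$ and $E_e'(g)$ are vector fields on $\bR^d$, linear in $e$.
Their coefficients and all their derivatives in $(g,x)$ are
$O(\rho^{\ell+1})$ when $e$ and $g$ range over bounded sets.
\end{lemma}

\begin{proof}
Let $b\in\fg$, $V=Z(g)$, and $W=Z(b)$. By Duhamel's formula, the derivative
of $\pi(g)=e^V$ in the direction $b$ is
$$
\partial_b\pi(g)=\pi(g)\int_0^1e^{-\theta V}We^{\theta V}\,d\theta .
$$
Taylor's formula in $\theta$ shows that the integral equals
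$$
\sum_{j<\ell}\frac{(-\ad_V)^jW}{(j+1)!}
+\int_0^1\frac{(1-\theta)^\ell}{\ell!}\,
e^{-\theta V}\big((-\ad_V)^\ell W\big)e^{\theta V}\,d\theta .
$$
By Lemma \ref{l:frame}(a), the last term is $O(\rho^{\ell+1})$ with all
its derivatives. So is $\ad_V^jW-Z(\ad_g^jb)$, because it is a combination
of the $Z_J$, $|J|>\ell$, with coefficients polynomial in $g$.

Now $X_e$ at $g$ is $\partial_b$, where $b$ is the polynomial function of
$g$ determined by $\sum_{j<\ell}(-\ad_g)^jb/(j+1)!=e$. This proves the
first formula. For the second, write
$\partial_b\pi(g)=\int_0^1e^{\theta V}We^{-\theta V}d\theta\,\pi(g)$ and
replace $-\ad$ by $\ad$ throughout.
\end{proof}

Write $|\phi|_K$ for the norm of $\phi$ in $\cL_2(B_{K\rho}(x_0))$. For $g$
in a bounded set, $\exp Z(g)$ moves points by $O(\rho)$, and its
differential is bounded together with its inverse. Hence, for $g$ and $g'$
in a bounded set,
\begin{gather}
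|\pi(g)\phi|_K\le N|\phi|_{K+N},\qquad
|D\pi(g)\phi|_K\le N|D\phi|_{K+N},\label{eq:bdd}\\
|\pi(gg')\phi-\pi(g)\pi(g')\phi|_K\le N\rho^{\ell+1}|D\phi|_{K+N},
\label{eq:hom}
\end{gather}
where $N$ depends on the set but not on $K$. To get \eqref{eq:hom},
differentiate $\pi(g\cdot\theta g')\,\pi((1-\theta)g')\phi$ in
$\theta\in[0,1]$. By \eqref{eq:XY}, only the term containing $E_{g'}$
remains.

\begin{lemma}\label{l:gen}
For each $R>0$ there is an $n=n(q,\ell,R)$ with the following property.
Suppose that $0\in S=S^{-1}\subset\{|g|\le R\}$, and that the projection
of $S$ on $\fg_1$ contains the closed unit ball. Then every $g$ with
$|g|\le1$ is a product of $n$ elements of $S$.
\end{lemma}

\begin{proof}
Let $b\in\fg_j$ and $|b|\le K$. Then $b$ is a sum of at most $N(K)$
brackets $[v_1,[v_2,\dots,v_j]\cdots]$ with $v_i\in\fg_1$ and $|v_i|\le1$.
Lift each $v_i$ to an element of $S$. The iterated group commutator of the
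lifts agrees with this bracket modulo $\fg_{j+1}\oplus\dots\oplus\fg_\ell$.
Multiplying these commutators, we obtain a word in $S$ of length at most
$N(K)$ that equals $b$ modulo the higher layers.

Now multiply $g$ successively by inverses of such words so as to remove
its components in $\fg_1,\fg_2,\dots,\fg_\ell$. At each step the element
obtained is bounded in terms of $q,\ell,R$. Hence so is the length of the
next word.
\end{proof}

\section{The main estimates under a global condition}\label{s:global}

In this section we assume that \eqref{eq:H} holds with fixed $\nu$ and
$\tau_0$ for all $x\in\bR^d$, $\tau\le\tau_0$, and $0\le s\le1-\tau$. As
before, $r$ is the integer part of $\kappa$ and $\varepsilon=2/\kappa$.

\begin{lemma}\label{l:key}
For each integer $\ell\ge2r$ there are $\tau_1\in(0,1)$ and $N$ such that
the following holds. Let $\tau\le\tau_1$, $0\le s\le1-\tau$,
$|h|\le\tau^{\kappa/2}$, $\phi\in\bigcap_nH^n$, and $u(t)=P_{s,t}\phi$. Then
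\begin{equation}\label{eq:key}
\|\phi(\cdot+h)-\phi\|_2^2\le N\sum_k\int_s^{s+\tau}\|L_ku(t)\|_2^2\,dt
+N\tau^\ell\|\phi\|^2_{H^4}.
\end{equation}
\end{lemma}

\begin{proof}
Put $\rho=\tau^{1/2}$ and $t_1=s+\tau$. Fix $x_0$ and use the objects of
Section \ref{s:prelim}.

\emph{Step 1: a diffusion on the group.} For $\theta\in[0,\tau]$ let
$\cA_k(\theta)=\sum_ia^i_k(t_1-\theta)X_{e_i}$. Let $g_\theta$ be the
diffusion on $\fg$ that starts at $0$, has generator $\sum_k\cA_k^2$, and
has martingale part $\sqrt2\sum_k\int\cA_k(g_\theta)\,dw^k_\theta$. Here $w$
is a $d_1$-dimensional Wiener process.

The It\^o equation for $g_\theta$ is triangular. The diffusion and drift
coefficients of each layer are polynomials in the lower layers, with
coefficients bounded by $N|a|$ and $N|a|^2$ respectively. Since
$\int_I|a|^2dt=q$, the Burkholder--Davis--Gundy inequality and induction
on the layer bound every moment of $\sup_\theta|g_\theta|$ by a constant
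depending only on $q$, $\ell$, and the order of the moment. Choose
$R=R(q,\ell)$ so that
$$
\mathbb P(\sup_\theta|g_\theta|\ge R)\le1/8 .
$$
By the orthonormality of the $a^i$, the $\fg_1$-component of $g_\tau$ has
the Gaussian law $\gamma$ with mean zero and covariance twice the
identity, whatever the $a^i$ are.

Take $n$ from Lemma \ref{l:gen}, applied to a radius that bounds
$|g^{-1}g'|$ for $|g|,|g'|\le R$. Below we use \eqref{eq:bdd} and
\eqref{eq:hom} a bounded number of times, and each use enlarges the ball
by a bounded multiple of $\rho$. Choose $K_1$ large enough to accommodate
these enlargements in Step 3. Then choose $K_2>K_1$ large enough for
Steps 2 and 4. Both are independent of $x_0$, $I$, and $\phi$. Assume that
$K_2\rho\le1$, and set
$$
\Theta=\sup_{t\in I}\sum_{|\alpha|\le2}|D^\alpha u(t)|_{K_2},\qquad
\delta^2=\sum_k\int_I|L_ku(t)|^2_{K_2}\,dt+\rho^{2\ell}\Theta^2 .
$$

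\emph{Step 2: the variance is controlled by the energy.} Let
$F(\theta,g)=\pi(g)u(t_1-\theta)$. For each $x$ this function is smooth in
$g$ and Lipschitz in $\theta$. By the equation for $u$, \eqref{eq:XY}, and
Lemma \ref{l:frame}(b), for $|g|\le R$ we have
$$
\cA_kF=\pi(g)(L_k+\mathcal E_k)u,\qquad
\Big(\partial_\theta+\sum_k\cA_k^2\Big)F=\pi(g)\mathcal E_0u .
$$
Here $\mathcal E_k$ and $\mathcal E_0$ are differential operators in $x$ of
order at most two, depending on $(\theta,g)$. On $B_{K_2\rho}(x_0)$ their
coefficients are bounded by $N(1+|a|)\rho^\ell$ and $N(1+|a|^2)\rho^\ell$
respectively.

Let $\theta^*$ be the smaller of $\tau$ and the first time at which
$|g_\theta|=R$. Apply It\^o's formula and It\^o's isometry for each $x$,
integrate in $x$, and use \eqref{eq:bdd}. This gives
$$
\mathbb E\,|F(\theta^*,g_{\theta^*})-u(t_1)|_{K_1}^2\le N_1^2\delta^2 .
$$
Consider the compact set
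$$
S_0=\{g:\ |g|\le R,\ \ |\pi(g)\phi-u(t_1)|_{K_1}\le3N_1\delta\}.
$$
By Chebyshev's inequality,
$\mathbb P(g_\tau\in S_0)\ge1-\frac18-\frac19>\frac34$.

\emph{Step 3: almost invariance under the group.} The projection $B$ of
$S_0$ on $\fg_1$ satisfies $\gamma(B)>3/4$. If $v\in\fg_1$ and $|v|\le1$,
then $|\gamma(B+v)-\gamma(B)|\le1/(2\sqrt\pi)<1/2$. Hence $B$ meets $B+v$,
as in the proof of Steinhaus's theorem. Thus Lemma \ref{l:gen} applies to
$S=S_0^{-1}S_0$, and each $g$ with $|g|\le1$ can be written as
$$
g=g_1^{-1}g_2\cdots g_{2n-1}^{-1}g_{2n},\qquad g_i\in S_0 .
$$
Let $T_i=\pi(g_1)^{-1}\pi(g_2)\cdots\pi(g_{2i-1})^{-1}\pi(g_{2i})$, and let
$T_0$ be the identity. By \eqref{eq:hom} and \eqref{eq:bdd},
$|\pi(g)\phi-T_n\phi|_2\le N\rho^{\ell+1}\Theta$. Moreover,
$$
T_n\phi-\phi=\sum_{i=1}^nT_{i-1}\pi(g_{2i-1})^{-1}
\big(\pi(g_{2i})\phi-\pi(g_{2i-1})\phi\big),
$$
and $|\pi(g_{2i})\phi-\pi(g_{2i-1})\phi|_{K_1}\le6N_1\delta$. It follows that
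\begin{equation}\label{eq:inv}
|\pi(g)\phi-\phi|_2\le N\delta\qquad\text{for all }|g|\le1 .
\end{equation}

\emph{Step 4: translations.} Fix a smooth $\chi$ supported in $\{|g|<1\}$
with $\int\chi\,dg=1$, and let $v=\int\chi(g)\pi(g)\phi\,dg$. By
\eqref{eq:inv}, $|v-\phi|_2\le N\delta$. The fields $Y_e$ are divergence
free, so the second formula in \eqref{eq:XY} gives
$$
Z(e)v=-\int(Y_e\chi)(g)\,\big(\pi(g)\phi-\phi\big)\,dg
-\int\chi(g)E'_e(g)\pi(g)\phi\,dg .
$$
Hence $|Z_Jv|_2\le N\delta$ for $|J|\le r$.

We have $\ell+2-r>\kappa$. So for small $\rho$, \eqref{eq:H} and
Lemma \ref{l:frame}(c) with $\xi=Dv(x)$ give
$\rho^\kappa|Dv|\le N\sum_{|J|\le r}|Z_Jv|$ pointwise in $B_{2\rho}(x_0)$.
Since $|h|\le\rho^\kappa\le\rho$, we conclude that
\begin{equation}\label{eq:local}
|\phi(\cdot+h)-\phi|_1\le2|v-\phi|_2+|h|\,|Dv|_2\le N\delta .
\end{equation}

Finally, the equation for $u$ implies
$$
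\Theta^2\le N\sum_{|\alpha|\le2}|D^\alpha\phi|^2_{K_2}
+N\sum_{|\alpha|\le4}\int_I|D^\alpha u(t)|^2_{K_2}\,dt .
$$
Square \eqref{eq:local} and sum over $x_0\in\rho d^{-1/2}\mathbb Z^d$. The
balls $B_\rho(x_0)$ cover $\bR^d$, and the balls $B_{K_2\rho}(x_0)$ have
bounded overlap. Using \eqref{eq:energy} with $m=4$, we get \eqref{eq:key}.
\end{proof}

\begin{theorem}\label{t:smooth}
For all $m\in\bR$, $n=1,2,\dots$, and $0\le s<t\le1$,
\begin{equation}\label{eq:smooth}
\|P_{s,t}\phi\|_{H^{m+n\varepsilon/4}}\le
N(m,n)(t-s)^{-n/4}\|\phi\|_{H^m}.
\end{equation}
\end{theorem}

\begin{proof}
We first show that for all $i,j\geq0$ and $\|\psi\|_2\le1$,
\begin{equation}\label{eq:dyadic}
\int_s^1\|\Pi_jP_{s,t}\Pi_i\psi\|_2^2\,dt\le N2^{-j\varepsilon}.
\end{equation}
If $i>2j$, or if $j$ is bounded, this follows from \eqref{eq:offdiag},
because $\varepsilon\le2$. So let $i\le2j$ and
$\tau:=2^{-j\varepsilon}\le\tau_1$, where $\tau_1$ corresponds to a fixed
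$\ell\ge8\kappa+1$. Then $\tau^{\kappa/2}=2^{-j}$.

By Plancherel's theorem, $\|\Pi_j\phi\|_2^2$ is at most $N$ times the
average of $\|\phi(\cdot+h)-\phi\|_2^2$ over $|h|\le2^{-j}$. Let
$u(t)=P_{s,t}\Pi_i\psi$. By \eqref{eq:energy},
$\|u(t)\|^2_{H^4}\le N2^{16j}=N\tau^{-8\kappa}$. Applying Lemma \ref{l:key}
with initial time $t\in(s,1-\tau)$, we find
$$
\|\Pi_ju(t)\|_2^2\le N\sum_k\int_t^{t+\tau}\|L_ku\|_2^2\,d\theta+N\tau .
$$
Integrate in $t$ and use \eqref{eq:energy} with $m=0$. The result is at most
$N\tau$. The remaining values of $t$ form a set of length at most $\tau$.
This proves \eqref{eq:dyadic}.

Next, write
$$
P_{s,t}=\sum_l\frac1{t-s}\int_s^tP_{\theta,t}\tilde\Pi_l\,\Pi_lP_{s,\theta}
\,d\theta .
$$
By \eqref{eq:offdiag}, \eqref{eq:dyadic}, and the Cauchy--Schwarz
inequality,
$$
\|\Pi_jP_{s,t}\Pi_i\|_{2\to2}\le N\sum_l2^{-2|j-l|}
\big(2^{l\varepsilon}(t-s)\big)^{-1/2}
\le N\big(2^{j\varepsilon}(t-s)\big)^{-1/2}.
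$$
The geometric mean of this bound and \eqref{eq:offdiag} is
$N2^{-M|i-j|}(2^{j\varepsilon}(t-s))^{-1/4}$, with $M$ arbitrary. Young's
inequality for sequences now gives \eqref{eq:smooth} for $n=1$ and every
$m$. For general $n$, split $(s,t)$ into $n$ equal parts.
\end{proof}

From \eqref{eq:smooth} and \eqref{eq:offdiag} we obtain, for every $M$,
\begin{equation}\label{eq:decay}
\|\Pi_jP_{s,t}\Pi_i\|_{2\to2}\le N(M)\,2^{-M|i-j|}
\big(1+2^{j\varepsilon}(t-s)\big)^{-M}.
\end{equation}

\begin{theorem}\label{t:Lp}
Let $m\in\bR$ and $1<p<\infty$. Suppose that $f\in\bH^m_p$ and that
$f\in\cL_1((0,1),H^{m'})$ for some $m'$. Then
$\cR f(t):=\int_0^tP_{s,t}f(s)\,ds$ satisfies
$$
\|\cR f\|_{\bH^{m+\varepsilon}_p}\le N(m,p)\|f\|_{\bH^m_p}.
$$
\end{theorem}

\begin{proof}
By mollifying in $x$ we may assume that $m'$ is arbitrarily large. Let
$I_{j,0}=(0,2^{-j\varepsilon}]$, and let
$I_{j,n}=(2^{n-1-j\varepsilon},2^{n-j\varepsilon}]$ for $n\ge1$. For
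$i\in\mathbb Z$ define
$$
T_j^{i,n}F(t)=2^{j\varepsilon}\int_{I_{j,n}\cap(0,t)}
\Pi_jP_{t-\theta,t}\tilde\Pi_{j+i}F(t-\theta)\,d\theta .
$$
Then
\begin{equation}\label{eq:decomp}
2^{j(m+\varepsilon)}\Pi_j\cR f=\sum_{i\in\mathbb Z}\sum_{n\ge0}2^{-im}\,
T_j^{i,n}\big(2^{(j+i)m}\Pi_{j+i}f\big).
\end{equation}

Consider the operator $T^{i,n}:(F_j)\to(T_j^{i,n}F_j)$. By \eqref{eq:decay}
and Young's inequality in $t$, its norm in $\cL_2(Q,\ell_2)$ is at most
$N(M)2^{-M(|i|+n)}$ for every $M$.

Its norm in $\cL_{p_1}(Q,\ell_2)$ is at most $N(p_1)2^n$ for every
$p_1\in(1,\infty)$. Indeed, the projections act boundedly in this space.
The operator that remains after they are removed is pointwise dominated by
$e^{N_0}2^nM_j|F|$, with $R_j=2^{n-j\varepsilon}$, and Lemma \ref{l:max}
applies.

If $p\neq2$, choose $p_1$ so that $p$ lies strictly between $2$ and $p_1$,
and interpolate. In all cases the norm of $T^{i,n}$ in $\cL_p(Q,\ell_2)$ is
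at most $N(M)2^{-M(|i|+n)}$ for every $M$. Taking $M>|m|$, we can sum
\eqref{eq:decomp} in $\cL_p(Q,\ell_2)$.
\end{proof}

\section{Proof of Theorem \ref{t:main}: sufficiency}\label{s:suff}

\begin{lemma}\label{l:hom}
Assume the global condition of Section \ref{s:global}. Let $v$ be admissible
and $Lv=0$ in an open set $C\subset Q$. Then
$\zeta v\in\cL_\infty((0,1),H^m)$ for all $m$ and all
$\zeta\in C_0^\infty(C)$.
\end{lemma}

\begin{proof}
After shrinking $C$, we may assume that the assertion holds for one value of
$m$ and all $\zeta$. It suffices to deduce it for $m+\varepsilon/4$. We have
$$
L(\zeta v)=f:=f_0+\sum_kL_kf_k,\qquad
f_0=v\Big(\partial_t\zeta+\sum_kL_k^2\zeta\Big),\quad f_k=-2vL_k\zeta .
$$
The functions $f_0$ and $f_k$ belong to $\cL_\infty((0,1),H^m)$.

Fix $t$ and put $t_n=(1-2^{-n})t$. By uniqueness and Duhamel's formula,
$$
(\zeta v)(t)=\sum_{n\ge0}P_{t_{n+1},t}\,\phi_n,\qquad
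\phi_n=\int_{t_n}^{t_{n+1}}P_{s,t_{n+1}}f(s)\,ds .
$$
By \eqref{eq:energy}, $\|\phi_n\|_{H^m}\le N(2^{-n}t)^{1/2}$. So by
\eqref{eq:smooth} the $n$th term of the series has norm at most
$N(2^{-n}t)^{1/4}$ in $H^{m+\varepsilon/4}$. The sum is therefore bounded in
this space, uniformly in $t$.
\end{proof}

\begin{proof}[Proof that \emph{(i)} implies \emph{(ii)}]
First let $c=0$. Fix $(t_0,x_0)\in G$ and put
$C_R=\{|t-t_0|<R,\ |x-x_0|<R\}$, where $R$ is so small that
$\bar C_{3R}\subset G$. Following \cite{Kr1}, we add fields outside $C_R$.
Take a smooth $\eta$ that vanishes on $C_R$ and equals one outside $C_{2R}$,
and let
$$
L'=L-\sum_{i=1}^d(\eta D_i)^2 .
$$
Adding fields can only increase $\Gamma_r$, so $L'$ satisfies \eqref{eq:H} on
$\bar C_{3R}$. If $(s,x)\notin C_{3R}$ and $\tau\le R$, the new fields alone
contribute $\tau|\xi|^2\ge\tau^\kappa|\xi|^2$. Hence the results of
Section \ref{s:global} apply to $L'$.

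Let $u$ be admissible and $f=Lu\in\bH^m_{p,\loc}(G)$. Take
$\zeta\in C_0^\infty(C_R)$ equal to one on $C_{R/2}$, and let
$u_1=\cR(\zeta f)$, where $\cR$ is constructed from $L'$. By
Theorem \ref{t:Lp}, $u_1\in\bH^{m+\varepsilon}_p$. In $C_{R/2}$ we have
$L'(u-u_1)=0$. By Lemma \ref{l:hom} and Sobolev embeddings,
$u-u_1\in\bH^n_{p,\loc}(C_{R/2})$ for every $n$. Thus
$u\in\bH^{m+\varepsilon}_{p,\loc}(C_{R/2})$, and a partition of unity
completes the case $c=0$.

For general $c$, let $G'$ be open with compact closure in $G$. Both $u$ and
$Lu$ are admissible, so $u\in\bH^n_{p,\loc}(G')$ for some $n$. Then
$Lu\in\bH^{\min(m,n)}_{p,\loc}(G')$, and the case $c=0$ allows us to replace
$n$ by $\min(m,n)+\varepsilon$. After finitely many steps we reach
$m+\varepsilon$.
\end{proof}

\section{Proof of Theorem \ref{t:main}: necessity}\label{s:nec}

We shall test the equation on a bump function adapted to the brackets. The
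next lemma is a simple form of the scaling construction of \cite{NSW,St}.

\begin{lemma}\label{l:bump}
Let $W_1,\dots,W_{q_1}$ be vector fields on $\bR^d$ that span $\bR^d$ at $x_0$
and satisfy $[W_i,W_j]=\sum_kc_{ij}^kW_k$. Suppose that for each $n$ the
$C^n$-norms of the $W_i$ and the $c^k_{ij}$ are at most $K_n$, and that
$|W_i|\le\lambda$. Then there are a number $\omega>0$ and a smooth function
$\psi$ supported in $\bar B_{d\lambda}(x_0)$ with the following properties.

\emph{(a)} $\|W_{i_1}\cdots W_{i_n}\psi\|_p\le N(n)\,\omega^{1/p}$ for all
$n\ge0$ and $1\le p\le\infty$.

\emph{(b)} Let $V=\sum_i\beta_iW_i$ with a constant vector $\beta$,
$|\beta|\le1$. If $\xi\cdot V(x_0)\ge\max_i|\xi\cdot W_i(x_0)|$ for some
$\xi\ne0$, then $\|V\psi\|_2\ge\omega^{1/2}/N$.

The constants depend only on $d$, $q_1$, $n$, and the sequence $(K_j)$.
\end{lemma}

\begin{proof}
Renumber the fields so that the matrix $\mathsf W$ with columns
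$W_1(x_0),\dots,W_d(x_0)$ has the largest possible value of
$\omega:=|\det\mathsf W|$. By Cramer's rule, every $W_k(x_0)$ is a combination
of these columns with coefficients in $[-1,1]$. For $b\in\bR^d$, $|b|\le1$, put
$$
F_b=\exp(b^1W_1)\circ\dots\circ\exp(b^dW_d),\qquad\Phi(b)=F_b(x_0).
$$

We have
$$
\partial_\theta\,\exp(\theta W_i)^*W_k=\sum_l
\big(c^l_{ik}\circ\exp(\theta W_i)\big)\,\exp(\theta W_i)^*W_l .
$$
Solving this linear system, we see that $\exp(\theta W_i)^*W_k$ is a
combination of the $W_l$ whose coefficients have bounded derivatives of all
orders in $(\theta,x)$, $|\theta|\leq1$. The same is then true for pull-backs
by compositions of such flows. Also $(DF_b)^{-1}\partial F_b/\partial b^j$ is
the pull-back of $W_j$ by the composition of the last $d-j$ factors of $F_b$.
Evaluating at $x_0$, we get
$$
D\Phi(b)=DF_b(x_0)\,\mathsf W A(b),\qquad
W_k(\Phi(b))=DF_b(x_0)\,\mathsf W\gamma_k(b).
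$$
Here the matrix $A$ and the vectors $\gamma_k$ are bounded together with all
their derivatives, and $A(0)$ is the identity.

Hence, on a ball of fixed radius about $0$, the map $\Phi$ is a local
diffeomorphism and $|\det D\Phi|$ is comparable to $\omega$. On this ball the
fields $\hat W_k=\Phi^*W_k=A^{-1}\gamma_k$ are bounded together with all their
derivatives. The vectors $\hat W_1(0),\dots,\hat W_d(0)$ form the standard
basis.

Next we show that $\Phi$ is injective on $B_\delta(0)$ for a small fixed
$\delta$. Let $b,b'\in B_\delta(0)$ and $\Phi(b)=\Phi(b')=y$. By the inverse
function theorem, $b'=\exp(\hat U)(b)$, where $\hat U=\sum_{j\le d}z_j\hat W_j$
and $|z|\le4\delta$. Then $\exp(U)(y)=y$ for $U=\sum_{j\le d}z_jW_j$. We may
assume that $\|DU\|\le1/2$. Such a field has no nontrivial orbits of period
one (cf.\ \cite{Yo}). Indeed, along the orbit $y_\theta$, $0\le\theta\le1$,
Gronwall's inequality gives
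$$
|U(y_\theta)-U(y)|\le(e^{1/2}-1)|U(y)| .
$$
Since $\int_0^1U(y_\theta)\,d\theta=0$ and $e^{1/2}-1<1$, we get $U(y)=0$. So
$\hat U(b)=0$ and $b'=b$.

Take a fixed nonzero radial function $\chi\in C_0^\infty(B_\delta(0))$. Let
$\psi=\chi\circ\Phi^{-1}$ on $\Phi(B_\delta(0))$ and $\psi=0$ elsewhere. Then
(a) follows by a change of variables, and the assertion about the support is
clear.

In (b), let $\hat V=\Phi^*V$ and $z=\hat V(0)$, so that
$V(x_0)=\sum_{j\le d}z_jW_j(x_0)$. The hypothesis implies $\sum_j|z_j|\ge1$.
Since $\chi$ is radial,
$$
\|\hat V\chi\|_2\ge\|z\cdot D\chi\|_2-N\delta\|D\chi\|_2
\ge(d^{-1}-N\delta)\|D\chi\|_2 .
$$
This gives (b) if $\delta$ was chosen small enough.
\end{proof}

\begin{proof}[Proof that \emph{(iii)} implies \emph{(i)}]
Assertion (iii) does not depend on $c$, so let $c=0$. Fix a compact $K\subset G$
and a function $\zeta\in C_0^\infty(G)$ equal to one near $K$. The functions
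$u\in\bH^m_p$ with $Lu\in\bH^m_p$ form a Banach space. By (iii) and the closed
graph theorem,
\begin{equation}\label{eq:closed}
\|\zeta u\|_{\bH^{m+\varepsilon}_p}\le
N\big(\|Lu\|_{\bH^m_p}+\|u\|_{\bH^m_p}\big).
\end{equation}

Take $(s,x_0)\in K$, a unit vector $\xi$, and a small $\tau=\rho^2$. Apply
Lemma \ref{l:frame} with $\ell=2r+2$. Let $R\ge1$ be a large number to be chosen
below. We always take $\rho$ so small that $R\rho$ is small, and the constants
$N$ do not depend on $R$. Put
$$
\mu=R^r\,\Gamma_r^{1/2}(s,x_0,\tau,\xi)+(R\rho)^{r+1}.
$$
It suffices to prove that $\mu\ge\rho^\kappa/N$. Indeed, $r+1>\kappa$, so
\eqref{eq:H} then follows for small $\rho$. In particular, we may assume that
$\mu\le\rho$.

\emph{Step 1: the test function.} Let the family $(W_i)$ consist of the fields
$R^{|J|}Z_J$, $|J|\le r$, and $\mu D_1,\dots,\mu D_d$. Their $C^n$-norms are at
most $N(n)R\rho$.

Consider the bracket of two members of the first kind. If the total length is at
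most $r$, the Jacobi identity expresses it as a fixed linear combination of such
members. Otherwise its $C^n$-norm is at most $N(n)(R\rho)^{r+1}\le N(n)\mu$, so it
is a combination of the $\mu D_i$ with coefficients bounded in every $C^n$. A
bracket involving some $\mu D_i$ is also such a combination. Hence
Lemma \ref{l:bump} applies with $\lambda=NR\rho$.

By Lemma \ref{l:frame}(c), $|\xi\cdot W_i(x_0)|\le\mu$ for all $i$. So part (b) of
Lemma \ref{l:bump} applies to the constant field $V=\mu\,\xi\cdot D$. Fix an
integer $n>|m|+2$ and put $\phi=V^n\psi$. Plancherel's theorem and H\"older's
inequality give $\|V\psi\|_2\le\|\psi\|_2^{1-1/n}\|\phi\|_2^{1/n}$. Therefore
\begin{equation}\label{eq:phi}
\omega/N\le\|\phi\|_2^2\le N\omega .
\end{equation}
By Lemma \ref{l:bump}(a) and Bernstein's inequalities, for every
$p_1\in(1,\infty)$,
$$
\|\Pi_j\phi\|_{p_1}\le N\min\big\{(2^j\mu)^n,(2^j\mu)^{-n}\big\}\,\omega^{1/p_1}.
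$$
Hence $\sum_j2^{jm_1}\|\Pi_j\phi\|_{p_1}\le N\mu^{-m_1}\omega^{1/p_1}$ whenever
$|m_1|<n$. Together with \eqref{eq:offdiag}, this gives
\begin{equation}\label{eq:norms}
\|P_{s,t}\phi\|_{H^m_p}\le N\mu^{-m}\omega^{1/p},\qquad
\|\phi\|_{H^{-m-\varepsilon}_{p'}}\le N\mu^{m+\varepsilon}\omega^{1/p'},
\end{equation}
where $p'=p/(p-1)$.

\emph{Step 2: $\phi$ hardly changes during the time $\tau$.} By
Lemma \ref{l:bump}(a), $\|Z_iZ_j\phi\|_2\le NR^{-2}\omega^{1/2}$. Since
$\int_I|a|^2dt=q$, we get
$$
\sum_k\int_I\|A_k^2\phi\|_2\,dt\le NR^{-2}\omega^{1/2}.
$$
On the support of $\phi$, the coefficients of $L_k^2-A_k^2$ are at most
$N(R\rho)^{2r+2}\le N\mu^2$. The first and second derivatives of $\phi$ have
$\cL_2$-norms at most $N\mu^{-2}\omega^{1/2}$. Thus, for $t\in I$,
$$
\|P_{s,t}\phi-\phi\|_2=\Big\|\int_s^tP_{\theta,t}\sum_kL_k^2(\theta)\phi\,d\theta
\Big\|_2\le N(R^{-2}+\tau)\,\omega^{1/2}.
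$$
In view of \eqref{eq:phi}, we can now fix $R$ so large that
$(P_{s,t}\phi,\phi)\ge\omega/N$ for all small $\tau$ and all $t\in I$.

\emph{Step 3: conclusion.} For small $\tau$ we have $\zeta=1$ on
$I\times\operatorname{supp}\phi$. By Step 2, duality, and \eqref{eq:norms},
$$
\|\zeta(t)P_{s,t}\phi\|_{H^{m+\varepsilon}_p}\ge
\mu^{-m-\varepsilon}\omega^{1/p}/N,\qquad t\in I .
$$
Fix a nonzero $\eta\in C_0^\infty(0,1)$, and apply \eqref{eq:closed} to
$u(t)=\eta((t-s)/\tau)P_{s,t}\phi$. Since
$Lu=\tau^{-1}\eta'((t-s)/\tau)P_{s,t}\phi$, the first estimate in
\eqref{eq:norms} yields
$$
\tau^{1/p}\mu^{-m-\varepsilon}\omega^{1/p}\le
N\tau^{1/p-1}\mu^{-m}\omega^{1/p}.
$$
Hence $\mu\ge\tau^{1/\varepsilon}/N=\rho^\kappa/N$, as required.
\end{proof}

\section{Examples}\label{s:ex}

Unbounded coefficients below are understood to be cut off outside a large ball.
The simplest example is $\partial_t-|t-\frac12|^{\kappa-1}D_1^2$ with $d=1$. It
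satisfies $(\mathrm H_\kappa)$, and near $t=\frac12$ it satisfies no such
condition with a smaller exponent. So every $\varepsilon\in(0,2]$ occurs as an
optimal gain.

\begin{example}[A measurable drift]
Let $x=(v,y)\in\bR^n\times\bR^n$. Suppose that $L_1,\dots,L_{d_1}$ differentiate
only in $v$ and that $\sum_kL_k^2$ is uniformly elliptic in $v$. Let
$L_0=b\cdot D_y+b'\cdot D_v$, where $e\cdot(D_vb)e\ge\nu>0$ for all unit vectors
$e$. All coefficients are in $BC_b^\infty$. Then $(\mathrm H_3)$ holds, and
solutions gain $2/3$ of a derivative.

To see this, take $|\xi|=1$ and let $\xi(t)=(\xi_v(t),\xi_y(t))$ solve
$\dot\xi=-(D\sigma^0)^*\xi$ along $\Psi_{s,t}(x)$, with $\xi(s)=\xi$. The first
term of $\Gamma_3$ is at least $N^{-1}\int_I|\xi_v(t)|^2dt$. Fix a small
$\delta>0$ and let $\tau$ be small. If $|\xi_v(s)|\ge\delta$, the integral is at
least $\delta^2\tau/4$. Otherwise put $e=\xi_y(s)/|\xi_y(s)|$. Since
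$\dot\xi_v=-(D_vb)^*\xi_y-(D_vb')^*\xi_v$, the derivative of $e\cdot\xi_v(t)$ is at
most $-\nu/2$ on $I$. So the integral is at least $\tau^3/N$.
\end{example}

\begin{example}[Brackets at different times]
Let $d=3$, $d_1=1$, $L_0=0$, and let $E\subset(0,1)$ be measurable. Put $L_1=D_1$
for $t\in E$ and $L_1=D_2+x^1D_3$ for $t\notin E$. At any one time there is only
one field, and all brackets at equal times vanish. However, for $r\ge2$,
$$
\Gamma_r=|I\cap E|\,\xi_1^2+|I\setminus E|\,(\xi_2+x^1\xi_3)^2
+2|I\cap E|\,|I\setminus E|\,\xi_3^2 .
$$
Thus, for $\kappa\geq2$, solutions gain $2/\kappa$ derivatives if and only if
$|I\cap E|\,|I\setminus E|\ge\nu|I|^\kappa$ locally uniformly.

Such sets exist for every $\kappa>2$. Take $\beta>0$, $j_1=1$, and
$j_{n+1}=\lceil(1+\beta)j_n\rceil$. Let $F_n$ be the set of $t$ whose binary digits
in the places $j_n+1,\dots,j_{n+1}$ all vanish. Let $E$ consist of the $t$ that lie
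in a finite even number of the $F_n$. Consider a dyadic interval of length
$2^{-j}$, and take the first $n$ with $j_n\ge j$. The set $F_n$ is independent of
this interval and of the other sets $F_l$. Hence both $E$ and its complement occupy
a fraction of the interval that is at least $|F_n|\ge2^{-\beta(1+\beta)j}/N$. This
gives the inequality with $\kappa=2+\beta+\beta^2$.
\end{example}

\begin{example}[The pointwise condition with drift is not sufficient]
In $G=(0,1)\times(-1,1)^2$, with $x=(v,y)$, consider
$$
L=\partial_t-D_v^2+b(t)\,vD_y,\qquad|b(t)|=1 .
$$
The fields $L_1=D_v$ and $[L_1,L_0]=b(t)D_y$ span $\bR^2$ uniformly. Moreover,
$$
\Gamma_r=\int_I\Big(\xi_v-\xi_y\int_s^tb\,d\theta\Big)^2dt
$$
is positive definite for every interval $I$. Nevertheless, $L$ need not be
hypoelliptic in $x$.

Let $t_j=\frac12+2^{-j}$ and $\lambda_j=\exp(4^j)$ for $j\ge2$. For $j\geq3$, divide
$(t_j,t_{j-1})$ into equal intervals of length at most $1/\lambda_j$, and let $b$ be
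alternately $1$ and $-1$ on them. Put $b=1$ elsewhere. Then
$B_j(t)=\int_{t_j}^tb\,d\theta$ satisfies $\lambda_j|B_j|\le1$ on $(t_j,t_{j-1})$.

Let $z_j(t,v)$ solve $\partial_tz=(D_v-i\lambda_jB_j)^2z$ for $t>t_j$, starting from
the unit mass at $v=2$. Put $z_j=0$ for $t\le t_j$. The Fourier transform in $v$
gives
$$
|z_j(t,v)|=\frac1{\sqrt{4\pi(t-t_j)}}\exp\Big(-\frac{(v-2)^2}{4(t-t_j)}
-\lambda_j^2\min_{a\in\bR}\int_{t_j}^t(B_j-a)^2d\theta\Big).
$$
The functions $u_j=e^{i\lambda_j(y-B_j(t)v)}z_j$ are continuous and uniformly bounded
in $G$, and they satisfy $Lu_j=0$ there. On the other hand,
$$
|D_yu_j(t_{j-1},0,0)|\ge\exp(4^j-2^j-1)/N\to\infty .
$$
The bounded continuous solutions of $Lu=0$ in $G$ form a Banach space. If all of
them had $D_yu$ bounded on $[\frac12,\frac34]\times[-\frac12,\frac12]^2$, the closed
graph theorem, applied to the real and imaginary parts of the $u_j$, would
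contradict the last display. So there is a bounded solution for which $D_yu$ is not
locally bounded.

Thus neither the pointwise bracket condition with drift nor the mere positivity of
$\Gamma_r$ can replace \eqref{eq:H} in Corollary \ref{c:hypo}.
\end{example}

\begin{thebibliography}{99}

\bibitem{BA} G. Ben Arous, \emph{Flots et s\'eries de Taylor stochastiques},
Probab. Theory Related Fields 81 (1989), 29--77.

\bibitem{Br} M. Bramanti, \emph{Space regularity for evolution operators modeled on
H\"ormander vector fields with time dependent measurable coefficients},
arXiv:1903.07327.

\bibitem{CaM} P. Cattiaux and L. Mesnager, \emph{Hypoelliptic non-homogeneous
diffusions}, Probab. Theory Related Fields 123 (2002), 453--483.

\bibitem{CHM} P.-E. Chaudru de Raynal, I. Honor\'e, and S. Menozzi, \emph{Sharp
Schauder estimates for some degenerate Kolmogorov equations}, arXiv:1810.12227.

\bibitem{DS} N. Dunford and J.T. Schwartz, ``Linear operators, Part I'',
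Interscience, New York, 1958.

\bibitem{DR} J. Duoandikoetxea and J.L. Rubio de Francia, \emph{Maximal and singular
integral operators via Fourier transform estimates}, Invent. Math. 84 (1986),
541--561.

\bibitem{FP} C. Fefferman and D.H. Phong, \emph{Subelliptic eigenvalue problems},
pp. 590--606 in Conference on harmonic analysis in honor of Antoni Zygmund,
Wadsworth, Belmont, CA, 1983.

\bibitem{Ho} L. H\"ormander, \emph{Hypoelliptic second order differential
equations}, Acta Math. 119 (1967), 147--171.

\bibitem{KK} I. Kim and K.-H. Kim, \emph{On the second order derivative estimates for
degenerate parabolic equations}, arXiv:1711.04081.

\bibitem{Kr1} N.V. Krylov, \emph{H\"ormander's theorem for parabolic equations with
coefficients measurable in the time variable}, SIAM J. Math. Anal. 46 (2014),
854--870.

\bibitem{Kr2} N.V. Krylov, \emph{H\"ormander's theorem for stochastic partial
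differential equations}, St. Petersburg Math. J. 27 (2016), 461--479.

\bibitem{KS} S. Kusuoka and D. Stroock, \emph{Applications of the Malliavin calculus,
II}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 32 (1985), 1--76.

\bibitem{LPP} G. Lucertini, S. Pagliarani, and A. Pascucci, \emph{Optimal regularity
for degenerate Kolmogorov equations with rough coefficients}, arXiv:2204.14158.

\bibitem{NSW} A. Nagel, E.M. Stein, and S. Wainger, \emph{Balls and metrics defined by
vector fields I: Basic properties}, Acta Math. 155 (1985), 103--147.

\bibitem{OR} O.A. Oleinik and E.V. Radkevich, ``Second order equations with
nonnegative characteristic form'', Plenum Press, New York, 1973.

\bibitem{Qi} J. Qiu, \emph{H\"ormander-type theorem for It\^o processes and related
backward SPDEs}, arXiv:1412.5481.

\bibitem{RS} L.P. Rothschild and E.M. Stein, \emph{Hypoelliptic differential operators
and nilpotent groups}, Acta Math. 137 (1976), 247--320.

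\bibitem{St} B. Street, \emph{Multi-parameter Carnot--Carath\'eodory balls and the
theorem of Frobenius}, Rev. Mat. Iberoam. 27 (2011), 645--732.

\bibitem{Tr} H. Triebel, ``Theory of function spaces'', Birkh\"auser, Basel, 1983.

\bibitem{Yo} J.A. Yorke, \emph{Periods of periodic solutions and the Lipschitz
constant}, Proc. Amer. Math. Soc. 22 (1969), 509--512.

\end{thebibliography}

\end{document}
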